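\documentclass[a4paper,11pt]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Lt}{\otimes^{\mathrm L}}
\newcommand{\rH}{\mathrm H}
\newcommand{\bH}{\mathbf H}
\newcommand{\sD}{\mathsf D}

\title{Frobenius descent and Hodge theory modulo $p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the degeneration and vanishing theorems of Deligne and Illusie hold in every dimension up to bounded torsion. For a smooth proper scheme over $W_n(k)$, the Hodge filtration splits, and Kodaira--Akizuki--Nakano vanishing holds, up to a power of $p$ whose exponent is bounded in terms of the dimension alone. No lifting to characteristic zero is assumed. We deduce that a Fano variety of dimension $d$ lifts to characteristic zero as soon as it lifts modulo $p^{N}$ with $N = 2\lceil 2(d+1)/(p-1)\rceil+1$. We also treat Calabi--Yau varieties and ramified bases.
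\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%
\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This article starts from the last results of \cite{GLQ}, where Michel Gros, Bernard Le Stum and Adolfo Quir\'os use their Cartier transform to show that Frobenius acts on prismatic cohomology as an isomorphism up to a power of $(p)_q$. Their transform is a $q$-deformation of the one of Arthur Ogus and Vadim Vologodsky (\cite{OV}), which in turn extends the work of Pierre Deligne and Luc Illusie (\cite{DI}). The geometric output of this classical theory is that a smooth proper variety of dimension $d \leq p$ that lifts modulo $p^2$ satisfies Hodge degeneration and Kodaira vanishing. Deligne and Illusie asked whether the bound on the dimension is needed, and Alexander Petrov showed in \cite{Pet23} that degeneration can fail when $d = p+1$. We use the deformation in $q$ to find what remains true in every dimension.

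Let $k$ be a perfect field of characteristic $p$, $W$ its ring of Witt vectors, $R$ the ring of integers of a finite totally ramified extension of $W[1/p]$ and $\mathfrak d$ a generator of the different. We write $R_n := R/p^n$ and normalize valuations by $v(p) = 1$. Given $d \geq 1$, we set
\begin{equation} \label{const}
\varepsilon := v(\mathfrak d) + \frac 1{p-1}, \qquad b := \left\lceil 2(d+1)\varepsilon \right\rceil, \qquad c := \left\lceil \tfrac 12 (d+1)^3\varepsilon \right\rceil.
\end{equation}
The main case is $R = W$, where $\varepsilon = 1/(p-1)$. Let $X$ be a smooth proper scheme of relative dimension $d$ over $R_n$, for an arbitrary $n$. Our main result (theorem \ref{split}) is that \emph{the Hodge filtration on $\RG_{\mathrm{dR}}(X/R_n)$ splits up to $p^{2c}$}. In particular, $p^{2c}$ kills all the differentials of the Hodge--de Rham spectral sequence. We also show (theorem \ref{vanish}) that, for $L$ ample,
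\[
p^{2b}\, \rH^j(X, \Omega^i_X \otimes L^{-1}) = 0 \quad \text{when} \quad i + j < d.
\]
Since these exponents depend neither on $X$ nor on $n$, they can be used to construct liftings by successive approximation. We obtain that \emph{a Fano variety of dimension $d$ that lifts to $R_{2b+1}$ lifts to $R$} (theorem \ref{fano}). There is a similar criterion for Calabi--Yau varieties, in which crystalline torsion also enters (theorem \ref{cy}).

Let us compare this with earlier work. When $R = W$ and $d < p$, degeneration modulo powers of $p$ goes back to Jean-Marc Fontaine and William Messing (\cite{FM}). When $d > p$, there are partial decompositions of the de Rham complex modulo $p$, due to Piotr Achinger and Junecue Suh and to Vladimir Drinfeld, Bhargav Bhatt and Jacob Lurie (\cite{AS}, \cite{BL}), as well as results under additional splitting hypotheses (\cite{Pet25}, \cite{IY}). For a smooth proper formal scheme over $R$ itself, one can use the \'etale cohomology of the generic fiber, and torsion is then controlled by integral $p$-adic Hodge theory (\cite{BMS}, \cite{Li}, \cite{LL}, \cite{GL}). Our schemes have no generic fiber, and the applications to liftings require precisely this case. The closest work in this direction is that of Jeremy Hahn, Ishan Levy and Andrew Senger (\cite{HLS}), who attach $F$-gauges and \'etale cohomology modulo $p^m$ to smooth schemes over $\mathbb Z/p^n$ when $n$ is a large enough multiple of $m$. For a bound that is uniform in $n$, we need the difference $n - m$ to remain bounded instead.

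We have not optimized the constants, and we do not know their correct order of growth in $d$. Our proofs give back exact vanishing and degeneration when $R = W$ and $p$ is large, but not in the whole range of \cite{DI}.

The article is organized as follows. In section \ref{sec1}, we consider a prism over which $X$ is defined and specialize it, compatibly with Frobenius, to a quotient of Fontaine's ring $A_{\mathrm{inf}}$ (proposition \ref{spec}). In section \ref{sec2}, we decompose the specialized Hodge--Tate complex up to explicit denominators. Section \ref{sec3} contains the vanishing theorem. As in the argument of Michel Raynaud in \cite{DI}, we descend from $L^p$ to $L$. In crystalline cohomology, each step would cost a new power of $p$. In the $q$-deformation, it costs a power of $(p)_q$, and the identity $(q-1)(p)_q = \phi(q-1)$ prevents these losses from accumulating. In section \ref{sec4}, we show that a truncated complex with a Frobenius isogeny extends, after a small correction, to all orders in $q-1$. This extension replaces the cohomology of a lifting, and we use it in section \ref{sec5} to split the Hodge filtration. The lifting theorems are in section \ref{sec6}. An appendix provides proofs of two statements on obstruction classes whose principle is well known.

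\textbf{Caveat:} On a ring or a scheme, an index $m$ always denotes reduction modulo $p^m$. In particular, $X_1$ is a thickening of the special fiber $X_k$ when $R$ is ramified. Smooth schemes are separated, of finite type and of pure relative dimension, and differential forms are relative to the base.

%%%%%%%%%%%%%%%%%%
\section{Prisms modulo $p^n$} \label{sec1}

We set up here the prismatic cohomology of a smooth $R_n$-scheme, following Bhatt and Peter Scholze (\cite{BS}), and we construct the specialization that is used in the rest of the article.

We write $R = W[x]/(E)$ with $E$ an Eisenstein polynomial and take for $\mathfrak d$ the class of $E'(x)$. We let $C$ be a completed algebraic closure of $R[1/p]$, with ring of integers $O$, and we consider Fontaine's map $\theta : A := W(O^\flat) \to O$. The ring $A$ is a local $W$-algebra whose Frobenius $\phi$ is bijective. We choose compatible primitive roots of unity and set
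\[
q := [(\zeta_p, \zeta_{p^2}, \ldots)], \qquad \mu := q - 1, \qquad \xi := (p)_q = 1 + q + \cdots + q^{p-1}, \qquad \nu := \phi(\mu) = \mu\xi.
\]
Then $\xi$ generates $\ker \theta$ and $v(\theta(\mu)) = 1/(p-1)$.

We fix two integers $m, s \geq 1$ and we set
\[
n := m + s, \qquad D := s(p-1), \qquad \Lambda := A/p^m = W_m(O^\flat), \qquad S := \Lambda/\nu^D.
\]
The elements $\mu$ and $\xi$ are nonzero divisors in $\Lambda$, and $\Lambda/\xi = O_m$. The Frobenius is bijective on $\Lambda$ and induces an endomorphism of $S$. The ideal $(p, \xi)$ is nilpotent in $S$.

\subsection*{Specialization}

We denote by $B$ the prismatic envelope of $p^n$ in $A$. We only need the following, which is example 7.9 of \cite{BS} applied to the regular element $p^n$ of $O$. The pair $(B, \xi)$ is a prism over $(A,\xi)$, the ring $B$ is $\xi$-torsion free, and there is a morphism of $\delta$-$A$-algebras
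\[
B^\circ := A[y]^\delta/(\xi y - p^n)_\delta \to B
\]
which is bijective modulo every power of $(p, \xi)$. Here $A[y]^\delta$ is the free $\delta$-$A$-algebra on $y$, and the index $\delta$ denotes the $\delta$-ideal generated by an element. The ring $\overline B := B/\xi$ is an $O_n$-algebra, so that the prism $B$ is bounded.

We denote by $F$ and $V$ the Frobenius and the Verschiebung on Witt vectors.

\begin{lem} \label{witt}
We have $p^{m-1}V(1) = p^m$ in $W(\mathbb Z/p^m)$.
\end{lem}

\begin{proof}
The vector $p^m - p^{m-1}V(1) \in W(\mathbb Z_p)$ has ghost components $(p^m, 0, 0, \ldots)$. Its coordinates therefore satisfy $w_0 = p^m$ and $p^iw_i = -\sum_{j<i} p^jw_j^{p^{i-j}}$ for $i > 0$. Since $mp^r - r \geq m$ for $r \geq 1$, we obtain $v(w_i) \geq m$ by induction.
\end{proof}

\begin{prop} \label{spec}
There exists a morphism of $A$-algebras $\rho : B \to S$ such that $\rho(y) = 0$ and $\rho \circ \phi = \phi \circ \rho$.
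\end{prop}

\begin{proof}
Since $(p,\xi)$ is nilpotent in $S$, we may replace $B$ with $B^\circ$. Recall that ring morphisms from a $\delta$-ring to $S$ correspond bijectively to $\delta$-morphisms to $W(S)$. Let $\iota : A \to W(S)$ correspond to the projection. By uniqueness, we have $F \circ \iota = \iota \circ \phi = W(\phi) \circ \iota$.

The binomial formula gives $\phi(\xi) = \nu^{p-1} + pu$ with $u \in 1 + \nu A$ invertible. This has two consequences. First,
\[
\delta(\nu^D) = \nu^D\, \frac{\phi(\xi)^D - \nu^{(p-1)D}}p \in \nu^DA.
\]
Thus $A/\nu^D$ is a $\delta$-ring and $\iota(\nu^D) = 0$. Second, expanding $(pu)^s = (\phi(\xi) - \nu^{p-1})^s$, we find $z \in A$ with $\phi(\xi)z \equiv p^s \bmod \nu^D$.

Set $y' := V(p^{m-1}\iota(z))$. Using lemma \ref{witt}, we get
\[
\iota(\xi)y' = V\left(p^{m-1}\iota(\phi(\xi)z)\right) = p^{n-1}V(1) = p^n.
\]
Hence $\iota$ extends to a $\delta$-morphism $\widetilde\rho : B^\circ \to W(S)$ with $y \mapsto y'$. The corresponding $\rho : B^\circ \to S$ kills $y$ because $y'$ is in the image of $V$. By lemma \ref{witt} again,
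\[
W(\phi)(y') = V\left(p^{m-1}F\iota(z)\right) = p^{m-1}V(1)\iota(z) = p^m\iota(z) = F(y').
\]
The $\delta$-morphisms $W(\phi) \circ \widetilde\rho$ and $F \circ \widetilde\rho = \widetilde\rho \circ \phi$ agree on $A$ and on $y$. They are therefore equal, and so $\phi \circ \rho = \rho \circ \phi$.
\end{proof}

From now on, every quotient of $S$, such as $O_m$, is a $B$-algebra through $\rho$.

\begin{rmk}
The idea of solving the equation $\xi y = p^n$ in Witt vectors comes from example 5.15 of \cite{BL} and was developed in \cite{Pet23} and \cite{HLS}. What matters here is that the solution is compatible with Frobenius, and that the loss $n - m$ depends only on $D$.
\end{rmk}

\subsection*{Prismatic complexes}

Let $Y$ be a smooth $R_n$-scheme of relative dimension $e$. We denote by $\Delta_Y$ the prismatic complex of $Y \otimes_{R_n} \overline B$ over $B$, pushed forward to the Zariski site of $Y$, and we set $\overline \Delta_Y := \Delta_Y \Lt_B \overline B$. As $Y$ is a noetherian space of finite dimension, cohomology commutes with derived extension of constant scalars. We use this without further mention.

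\begin{thm}[Bhatt--Scholze] \label{bs}
\begin{enumerate}
\item The complex $\Delta_Y$ is derived $(p,\xi)$-complete. Prismatic complexes, with their Frobenius, are functorial and commute with completed base change of bounded prisms.
\item The complex $\overline\Delta_Y$ is an algebra in the derived category of $\mathcal O_Y \otimes \overline B$-modules. Its cohomology, endowed with the Bockstein differential for $\xi$, is the differential graded algebra $\Omega^\bullet_Y \otimes \overline B$.
\item The truncation $\tau^{\leq 1}\overline\Delta_Y$ is isomorphic to the shifted cotangent complex $\mathrm L_{(Y \otimes \overline B)/B}[-1]$.
\item The linearized Frobenius $\varphi : \Delta_Y \widehat\otimes^{\mathrm L}_{B,\phi} B \to \Delta_Y$ is the composite of an isomorphism onto the d\'ecalage $\mathrm L\eta_\xi\Delta_Y$ and of the canonical map $\mathrm L\eta_\xi\Delta_Y \to \Delta_Y$.
\end{enumerate}
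\end{thm}

\begin{proof}
See theorem 1.8, theorem 6.3, proposition 4.15 and theorem 15.3 of \cite{BS}, respectively. We have trivialized all twists by means of $\xi$.
\end{proof}

By the derived Nakayama lemma on affine open subsets, the cohomology of $\Delta_Y$ lies in degrees $0, \ldots, e$. It is $\xi$-torsion free in degree $0$ because $\mathcal H^{-1}(\overline \Delta_Y) = 0$. Truncating a flat resolution on both sides, we can thus represent $\Delta_Y$ by a complex $(K, \partial)$ of $\xi$-torsion free sheaves placed in degrees $0, \ldots, e$. We write $\overline K := K/\xi K$. For $0 \leq i \leq e$, we define a subcomplex $K_i \subset K$ by
\[
K_i^j := K^j \ \text{ if } j < i, \qquad K_i^j := \xi^{j-i}\left\{x \in K^j, \ \partial x \in \xi K^{j+1}\right\} \ \text{ if } j \geq i.
\]

\begin{lem} \label{nyg}
\begin{enumerate}
\item We have $\xi^eK \subset K_i$, $K_e = K$ and $K_0 = \eta_\xi K$. In particular, multiplication by $\xi^e$ on the cone of $\varphi$ is zero in the derived category.
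\item The image of $K_i$ in $\overline K$ is $\tau^{\leq i}\overline K$. For $i < e$, there is an exact sequence
\[
0 \to K/K_{i+1} \overset{\xi}\longrightarrow K/K_i \to \overline K/\tau^{\leq i}\overline K \to 0.
\]
\item The composite $K_i \to \tau^{\leq i}\overline K \to \Omega^i_Y \otimes \overline B[-i]$ factors through a morphism of complexes $K_i/\xi^{e+1}K \to \Omega_Y^{\geq i} \otimes \overline B$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two assertions follow from the definition, which gives $K_i \cap \xi K = \xi K_{i+1}$, and from theorem \ref{bs}, which identifies the cone of $\varphi$ with $K/K_0$. For the last one, in degree $j \geq i$, we send $\xi^{j-i}x$ to the class of $x$ in $\mathcal H^j(\overline K)$. This kills $\xi^{e+1}K$. It commutes with the differentials because the Bockstein of the class of $x$ is the class of $\partial x/\xi$.
\end{proof}

We will use the fact that a derived $\xi$-complete complex of $B$-modules is perfect when its derived reduction modulo $\xi$ is (\cite[Tag 09AW]{Stacks}). Over a local ring such as $\Lambda$ or $S$, we always represent a perfect complex by a bounded complex of finite free modules.

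%%%%%%%%%%%%%%%%%%
\section{Hodge--Tate decomposition} \label{sec2}

We show that each cohomology sheaf of the specialized Hodge--Tate complex is a direct factor up to an explicit constant. The method, which combines antisymmetrization and duality, is the one of \cite{DI}.

We keep the notations of the previous section and set $\mathcal K_Y := \Delta_Y \Lt_B O_m$. Since the cohomology sheaves of $\overline\Delta_Y$ are flat over $\overline B$, extension of scalars along $\overline B \to O_m$ commutes with its truncations. In particular, the cohomology algebra of $\mathcal K_Y$ is $\Omega_Y^\bullet \otimes O_m$. We set
\[
\alpha_i := i!\, \mathfrak d^i, \quad \text{so that} \quad v(\alpha_i) \leq i\varepsilon.
\]

\begin{prop} \label{ht}
For $0 \leq i \leq e$, there exist morphisms
\[
\Omega^i_Y \otimes O_m[-i] \overset{s_i}\longrightarrow \mathcal K_Y \overset{r_i}\longrightarrow \Omega^i_Y \otimes O_m[-i]
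\]
in the derived category of $\mathcal O_Y \otimes O_m$-modules that induce on $\mathcal H^i$ multiplication by $\alpha_i$ and by $\alpha_{e-i}$ respectively.
\end{prop}

\begin{proof}
We start with $s_1$. By theorem \ref{bs}, the extension class of $\tau^{\leq 1}\overline\Delta_Y$ is the boundary map of the transitivity triangle for $B \to \overline B \to \mathcal O_Y \otimes \overline B$. The triple $W \to R_n \to \mathcal O_Y$ maps to this one. Hence the boundary map factors through the pullback to $Y$ of the shift of
\[
u : \mathrm L_{R_n/W} \to \mathrm L_{\overline B/B} = (\xi B/\xi^2B)[1] \simeq \overline B[1].
\]
We have $\mathrm L_{R_n/W} = [J/J^2 \to R_n\,\mathrm dx]$ with $J := (E, p^n) \subset W[x]$. The module $J/J^2$ is free on $E$ and $p^n$, and the differential sends them to $\mathfrak d\,\mathrm dx$ and $0$. The map $u$ is induced by any $W$-morphism $W[x] \to B$ that lifts $R_n \to \overline B$, and it sends $p^n = \xi y$ to $y$. Thus $\rho \circ u$ sends $p^n$ to $0$ and $E$ to some $a \in O_m$. The assignment $\mathrm dx \mapsto a$ is then a homotopy between $\mathfrak d\,(\rho \circ u)$ and zero. It follows that $\mathfrak d$ kills the extension class of $\tau^{\leq 1}\mathcal K_Y$, and this provides $s_1$.

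We let $s_0$ be the unit. For $i > 1$, we compose the antisymmetrization $\Omega^i_Y \to (\Omega^1_Y)^{\otimes i}$ (without denominator) with $s_1^{\otimes i}$ and with the multiplication of $\mathcal K_Y$. This induces $\pm\alpha_i$ on $\mathcal H^i$, and gives $s_i$ after adjusting the sign. Finally, consider
\[
\mathcal K_Y \otimes \Omega_Y^{e-i}[i-e] \overset{1 \otimes s_{e-i}}\longrightarrow \mathcal K_Y \Lt \mathcal K_Y \to \mathcal K_Y \to \Omega_Y^e \otimes O_m[-e].
\]
Since $\mathcal Hom(\Omega_Y^{e-i}, \Omega_Y^e) = \Omega^i_Y$, we obtain $\pm r_i$ by adjunction.
\end{proof}

%%%%%%%%%%%%%%%%%%
\section{Frobenius descent and vanishing} \label{sec3}

We prove here the vanishing theorem. A line bundle does not define a prismatic crystal in general, and we use the cohomology of the associated $\mathbb G_m$-torsor instead.

We let $X$ be a smooth projective $R_n$-scheme of relative dimension $d \geq 1$ and $L$ an ample invertible sheaf on $X$. We apply the previous sections to
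\[
\pi : Y := \mathrm{Spec}\Big(\bigoplus_{w \in \mathbb Z} L^w\Big) \to X,
\]
so that $e = d+1$. We assume that $D \geq 2e$.

\subsection*{Weights}

The action of $\mathbb G_m$ gives a decomposition $\pi_*\Omega^i_Y = \bigoplus_w \Omega^i(w)$, in which $\Omega^i(w) = \Omega^i(0) \otimes L^w$ is a vector bundle on $X$.

\begin{lem} \label{weights}
For each $w \in \mathbb Z$, there exists a direct factor $\Delta(w)$ of $\mathrm R\pi_*\Delta_Y$ whose reduction modulo $\xi$ has cohomology sheaves $\Omega^i(w) \otimes \overline B$. The complex $M(w) := \RG(X, \Delta(w))$ is perfect over $B$, and multiplication by $\xi^e$ on $\phi^*M(w)$ factors through $M(pw)$.
\end{lem}

\begin{proof}
Let $B'$ be the completion of $B[t^{\pm 1}]$, with $\phi(t) = t^p$, and let $\mathrm{pr}_w : B' \to B$ be the coefficient of $t^w$. The point $t \in \mathbb G_m(B'/\xi)$ acts on $Y \otimes B'/\xi$ over $X$. By functoriality and base change, it defines an automorphism $\sigma_t$ of $\mathrm R\pi_*\Delta_Y \widehat\otimes^{\mathrm L}_B B'$ that commutes with Frobenius. Let $\Pi_w$ be the restriction of $(1 \otimes \mathrm{pr}_w) \circ \sigma_t$ to $\mathrm R\pi_*\Delta_Y$.

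With two variables, we have $\sigma_{tt'} = \sigma_t \circ \sigma_{t'}$. Taking the coefficient of $(tt')^w$ shows that $\Pi_w$ is idempotent. Idempotents split in the derived category, and we let $\Delta(w)$ be the image of $\Pi_w$. On the cohomology sheaves modulo $\xi$, the map $\Pi_w$ is the projection on the forms of weight $w$. Thus $M(w) \Lt_B \overline B$ is a successive extension of the perfect complexes
\begin{equation} \label{graded}
\RG(X, \Omega^i(w)) \Lt_{R_n} \overline B\,[-i], \qquad 0 \leq i \leq e.
\end{equation}
Since $M(w)$ is derived complete, it is perfect.

From $\mathrm{pr}_{pw} \circ \phi = \phi \circ \mathrm{pr}_w$, we get $\Pi_{pw} \circ \varphi = \varphi \circ \phi^*\Pi_w$. Hence $\varphi$ induces a morphism $\phi^*M(w) \to M(pw)$ whose cone is a direct factor of the cone of $\varphi$ on $\RG(Y, \Delta_Y)$. By lemma \ref{nyg}, multiplication by $\xi^e$ is zero on this cone, and the last assertion follows.
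\end{proof}

\subsection*{Descent}

The ring $S$ is not flat over $B$, and annihilators of cohomology groups behave badly under base change. We work with homotopies instead.

\begin{dfn}
Let $(P, \partial)$ be a bounded complex of finite free modules. A scalar $\lambda$ \emph{kills $P$ below $d$} if there exists an endomorphism $h$ of degree $-1$ such that $\partial h + h\partial = \lambda$ on $P^j$ for all $j < d$.
\end{dfn}

\begin{rmks}
\begin{enumerate}
\item The property is stable under base change, and it implies that $\lambda\rH^j(P) = 0$ for $j < d$.
\item Suppose that $\lambda$ kills $P$ below $d$ and that multiplication by $\lambda'$ on $P'$ factors through $P$ up to homotopy. Then $\lambda\lambda'$ kills $P'$ below $d$. Indeed, if $u : P' \to P$ and $u' : P \to P'$ satisfy $u'u = \lambda' + \partial h' + h'\partial$, we can use $u'hu - \lambda h'$. In particular, the property only depends on $P$ in the derived category.
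\end{enumerate}
\end{rmks}

We set $f := \nu^e\xi$ and $f' := \phi^{-1}(f) = \mu^e\phi^{-1}(\xi)$. Since $\phi^{-1}(\xi)$ divides $\mu$ and $D \geq 2e$, both $f$ and $f'$ divide $\nu^D$. Descending along Frobenius takes us from precision $f$ to precision $f'$. The next lemma restores the precision.

\begin{lem} \label{regain}
Let $P$ be a bounded complex of finite free $S$-modules. If $\mu^e$ kills $P/f'P$ below $d$, then $\mu^e$ kills $P/fP$ below $d$.
\end{lem}

\begin{proof}
We lift the homotopy to an endomorphism $h$ of $P$. For $j < d$, we have $\partial h + h\partial = \mu^eU_j$ on $P^j$, where $U_j \equiv 1 \bmod \phi^{-1}(\xi)$ is invertible. Since $\partial h + h\partial$ commutes with $\partial$, we get $\mu^e(\partial U_{j-1} - U_j\partial) = 0$ for $j < d$. The annihilator of $\mu^e$ in $S$ is generated by $\mu^{D-e}\xi^D$, which is a multiple of $f$. Hence $\partial U_{j-1}^{-1} \equiv U_j^{-1}\partial \bmod f$.

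Define $h' := U_{j-1}^{-1}h$ on $P^j$ for $j \leq d$, and $h' := 0$ in higher degree. On $P^j$ with $j < d$, we obtain $\partial h' + h'\partial \equiv U_j^{-1}(\partial h + h\partial) = \mu^e \bmod f$.
\end{proof}

\begin{prop} \label{qkod}
For all $w < 0$, the element $\mu^e$ kills $M(w) \Lt_B \Lambda/f$ below $d$.
\end{prop}

\begin{proof}
Assume first that $w \ll 0$. By Serre duality and Serre vanishing on $X_k$, the complexes \eqref{graded} have no cohomology in degree less than $d$ after extension of scalars to the residue field of $S$. A minimal complex representing $M(w) \Lt_B S$ is then zero in these degrees, and there is nothing to prove.

It is therefore sufficient to deduce the assertion for $w$ from the assertion for $pw$. By lemma \ref{weights} and the second remark above, the element
\[
\mu^e\xi^e = \phi(\mu^e)
\]
kills $(\phi^*M(w)) \Lt_B \Lambda/f$ below $d$. Since $\rho$ commutes with $\phi$, this complex is the base change of $M(w) \Lt_B \Lambda/f'$ along the \emph{isomorphism} $\phi : \Lambda/f' \simeq \Lambda/f$. Thus $\mu^e$ kills $M(w) \Lt_B \Lambda/f'$ below $d$. We conclude by applying lemma \ref{regain} to $M(w) \Lt_B S$.
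\end{proof}

In the next statement, $n$ is arbitrary and $b$ is as in \eqref{const}.

\begin{thm} \label{vanish}
Let $X$ be a smooth projective $R_n$-scheme of relative dimension $d$, $L$ an ample invertible sheaf on $X$ and $i + j < d$. Then $\rH^j(X_m, \Omega^i \otimes L^{-1})$ is killed by $p^b$ if $m \leq n - b$, and by $p^{2b}$ if $m = n$.
\end{thm}

\begin{proof}
For the first assertion, we may assume that $n = m + b$ and take $s = b$, so that $D \geq 2e$. The complex $\mathcal K(-1) := \Delta(-1) \Lt_B O_m$ is a direct factor of $\mathrm R\pi_*\mathcal K_Y$. Composing $\mathrm R\pi_*(s_i)$ and $\mathrm R\pi_*(r_i)$ with the inclusions and projections in weight $-1$, we obtain morphisms of complexes of sheaves of $O_m$-modules
\[
\Omega^i(-1) \otimes O_m[-i] \to \mathcal K(-1) \to \Omega^i(-1) \otimes O_m[-i]
\]
in the derived category. The composite is determined by its effect on $\mathcal H^i$, so it is multiplication by $\alpha_i\alpha_{e-i}$. By proposition \ref{qkod}, $\theta(\mu)^e$ kills $\rH^{i+j}(X, \mathcal K(-1))$. Hence $\rH^j(X_m, \Omega^i(-1)) \otimes_R O$ is killed by $\theta(\mu)^e\alpha_i\alpha_{e-i}$, whose valuation is at most $2e\varepsilon \leq b$. As $O$ is faithfully flat over $R$, we see that $p^b$ kills $\rH^j(X_m, \Omega^i(-1))$.

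Let $\vartheta$ denote contraction with the Euler vector field of $Y/X$. Its kernel on $\Omega^i(-1)$ is $\Omega_X^i \otimes L^{-1}$, and Cartan's formula reads $\mathrm d\vartheta + \vartheta\mathrm d = -1$ in weight $-1$. Thus $-\vartheta\mathrm d$ is an $R$-linear retraction of $\Omega^i(-1)$ onto $\Omega^i_X \otimes L^{-1}$, and the first assertion follows.

The second one is trivial when $n \leq b$. Otherwise, multiplication by $p^b$ on $\Omega^i_X \otimes L^{-1}$ factors through the reduction of this sheaf modulo $p^{n-b}$, to which the first assertion applies.
\end{proof}

\begin{rmk}
When $R = W$ and $p > 2d+3$, we have $b = 1$ and the proof provides an annihilator of valuation less than $1$. The groups are then zero for $m \leq n-1$, as in the theorem of Deligne, Illusie and Raynaud.
\end{rmk}

%%%%%%%%%%%%%%%%%%
\section{Approximation of Frobenius complexes} \label{sec4}

This section is purely algebraic. We use a Newton iteration, in the spirit of Ren\'ee Elkik's approximation theorem (\cite{Elk}), in order to pass from $S$ to $\Lambda$.

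We fix $d \geq 1$ and we assume that $D \geq 3d+1$.

\begin{dfn}
A \emph{Frobenius complex} over $\Lambda$ or $S$ is a bounded complex $P$ of finite free modules, endowed with a morphism of complexes $\varphi : \phi^*P \to P$ such that multiplication by $\xi^d$ is homotopic to zero on the cone of $\varphi$.
\end{dfn}

\begin{prop} \label{newton}
If $P$ is a Frobenius complex over $S$, then there exists a Frobenius complex $\widetilde P$ over $\Lambda$ such that $\widetilde P/\xi^{d+1}\widetilde P \simeq P/\xi^{d+1}P$ as complexes.
\end{prop}

\begin{proof}
The ring $\Lambda$ is complete for the ideal $\mathfrak a := (p, \mu)$, which contains $\xi$ and is stable under $\phi$. In this proof, we set
\[
g := \mu^{3d+1}\xi^{d+1} \quad \text{and} \quad f := \xi^dg.
\]
Then $f$ divides $\nu^D$, and
\begin{equation} \label{est}
g \in \xi^d\mathfrak a, \qquad g^2 \in f\mathfrak a, \qquad \phi(g) = \xi^df\,\phi(\xi)^{d+1} \in \xi^df\mathfrak a.
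\end{equation}

We choose bases and lift the modules $P^j$ to $\Lambda$. Given matrices $\partial$ and $\varphi$ over $\Lambda$, of degrees $1$ and $0$, we consider the endomorphism of degree $1$ of the graded module $P \oplus \phi^*P[1]$ given by
\[
\sD(\partial, \varphi) := \begin{pmatrix} \partial & \varphi \\ 0 & -\phi(\partial) \end{pmatrix}, \quad \text{so that} \quad \sD(\partial, \varphi)^2 = \begin{pmatrix} \partial^2 & \partial\varphi - \varphi\phi(\partial) \\ 0 & \phi(\partial^2) \end{pmatrix}.
\]
Lifting the data of $P$, we get $\sD_0 = \sD(\partial_0, \varphi_0)$ and an endomorphism $H$ of degree $-1$ such that $\sD_0^2 \equiv 0$ and $\sD_0H + H\sD_0 \equiv \xi^d$ modulo $f$. We shall construct $\sD_r = \sD(\partial_r, \varphi_r)$ for all $r \geq 0$ with
\[
\sD_r^2 \equiv 0 \mod f\mathfrak a^r \qquad \text{and} \qquad \sD_{r+1} \equiv \sD_r \mod g\mathfrak a^r.
\]

Assume that $\sD_r$ is given. Since $\sD_r \equiv \sD_0 \bmod g$, we have $\sD_rH + H\sD_r = \xi^d(1 + G)$ with $G \equiv 0 \bmod \mathfrak a$. The matrix $Z := \xi^{-d}\sD_r^2$ has entries in $g\mathfrak a^r$, and it commutes with $\sD_r$ because $\xi$ is a nonzero divisor. Therefore
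\[
(\sD_r - ZH)^2 = \sD_r^2 - Z(\sD_rH + H\sD_r) + (ZH)^2 = -\sD_r^2G + (ZH)^2 \equiv 0 \mod f\mathfrak a^{r+1}.
\]
We let $(\partial_{r+1}, \varphi_{r+1})$ be the first block row of $\sD_r - ZH$, and we compare the second block rows using the last relation in \eqref{est}. The second row of $Z$ is $(0, \xi^{-d}\phi(\partial_r^2))$, which vanishes modulo $f\mathfrak a^{r+1}$. The matrix $\phi(\partial_{r+1} - \partial_r)$ has entries in $\phi(g)\mathfrak a^r \subset f\mathfrak a^{r+1}$. Hence $\sD_{r+1} \equiv \sD_r - ZH \bmod f\mathfrak a^{r+1}$, and $\sD_{r+1}$ has the required properties.

The limit $\sD = \sD(\partial, \varphi)$ satisfies $\sD^2 = 0$ and $\sD \equiv \sD_0 \bmod g$. It defines a complex $\widetilde P$ that agrees with $P$ modulo $\xi^{d+1}$, and a morphism $\varphi : \phi^*\widetilde P \to \widetilde P$. We still have $\sD H + H\sD = \xi^d(1+G)$, where $1+G$ is invertible and commutes with $\sD$. Thus $H(1+G)^{-1}$ is a homotopy between $\xi^d$ and $0$ on the cone.
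\end{proof}

If $Q$ is a perfect complex of $W_m$-modules, we write $\mathrm{Ext}(Q, -)$ for the direct sum of all the $\mathrm{Ext}^j_{W_m}(Q, -)$. The contraction of annihilators under $\phi^{-1}$ in the next proof is a familiar device for Breuil--Kisin modules (see \cite{LL} for example).

\begin{lem} \label{torsion}
Let $\widetilde P$ be a Frobenius complex over $\Lambda$. There exists $\lambda \in A$ with $v(\theta(\lambda)) \leq (d+1)/(p-1)$ that kills the $\xi^\infty$-torsion of $\mathrm{Ext}(Q, \widetilde P)$ for every perfect complex $Q$ of $W_m$-modules.
\end{lem}

\begin{proof}
Denote this torsion submodule by $N(Q)$. Inverting $\xi$ in $\Lambda$, or $\phi(\xi)$, or $[\varpi]$ for a nonzero $\varpi$ in the maximal ideal of $O^\flat$, always gives the artinian local ring $W_m(C^\flat)$. The corresponding notions of torsion are thus the same.

Let $P'$ be a minimal complex homotopy equivalent to $\widetilde P[1/\xi]$. The map $\varphi$ induces a homotopy equivalence $\phi^*P' \to P'$ between minimal complexes, which is therefore an isomorphism. As $C^\flat$ is algebraically closed, each term of $P'$ has a basis of Frobenius invariant vectors (\cite{Katz}, proposition 4.1.1). In such bases, the differentials have entries in $\mathbb Z/p^m$. Hence $P' = P_{\text{\'et}} \otimes W_m(C^\flat)$ for a bounded complex $P_{\text{\'et}}$ of finite free $\mathbb Z/p^m$-modules.

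Clearing denominators, we find a $\varpi$ as above such that multiplication by $[\varpi]$ on $\widetilde P$ factors through $P_{\text{\'et}} \otimes \Lambda$ up to homotopy. Since $\Lambda$ is flat over $W_m$, the module $\mathrm{Ext}(Q, P_{\text{\'et}} \otimes \Lambda)$ is a direct sum of modules $\Lambda/p^r$, and has no $\xi$-torsion. It follows that $[\varpi]$, and a fortiori $\mu^d[\varpi]$, kills $N(Q)$ for all $Q$.

Now, $\varphi$ induces a $\Lambda$-linear map $\phi^*N(Q) \to N(\phi^*Q)$ whose kernel is killed by $\xi^d$. If $\mu^d[\varpi]$ kills all the $N(Q)$, then so does
\[
\phi^{-1}(\xi^d\mu^d[\varpi]) = \mu^d[\varpi^{1/p}].
\]
We can therefore take $\lambda := \mu^d[\varpi^{1/p^r}]$ for $r$ large enough.
\end{proof}

\begin{cor} \label{liftcl}
Let $P$ be a Frobenius complex over $S$. There exists $\lambda \in O$ with $v(\lambda) \leq (d+1)\varepsilon$ that kills the cokernel of
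\[
\mathrm{Ext}(Q, P/\xi^{d+1}P) \to \mathrm{Ext}(Q, P/\xi P)
\]
for every perfect complex $Q$ of $W_m$-modules.
\end{cor}

\begin{proof}
Let $\widetilde P$ be as in proposition \ref{newton}. Our cokernel is a quotient of the cokernel of $\mathrm{Ext}(Q, \widetilde P) \to \mathrm{Ext}(Q, \widetilde P/\xi\widetilde P)$. The latter is the $\xi$-torsion of $\mathrm{Ext}(Q, \widetilde P)$, to which lemma \ref{torsion} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%
\section{Hodge filtration} \label{sec5}

We now combine sections \ref{sec2} and \ref{sec4}. The first one lifts a class in Hodge cohomology to Hodge--Tate cohomology, and the second one lifts it further modulo $\xi^{d+1}$. It remains to move this lift into the subcomplex $K_i$, which maps to $\Omega^{\geq i}$.

We let $X$ be a smooth proper $R_n$-scheme of relative dimension $d \geq 1$ and we use section \ref{sec1} with $Y = X$. We still assume that $D \geq 3d+1$. By theorem \ref{bs}, the complex $\RG(X, \Delta_X)$ is perfect. By proposition \ref{spec} and lemma \ref{nyg},
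\[
P := \RG(X, \Delta_X) \Lt_B S
\]
is a Frobenius complex.

\begin{prop} \label{surj}
Let $0 \leq i < d$ and let $Q$ be a perfect complex of $W_m$-modules. The cokernel of
\[
\mathrm{Ext}\left(Q, \RG(X_m, \Omega^{\geq i})\right) \otimes_R O \to \mathrm{Ext}\left(Q, \RG(X_m, \Omega^i)[-i]\right) \otimes_R O
\]
is killed by an element of $O$ of valuation at most $\frac 12d(d+1)(d+2)\varepsilon$.
\end{prop}

\begin{proof}
For a bounded complex $\mathcal F$ of sheaves of $B/\xi^{d+1}$-modules on $X$, we set
\[
\bH(\mathcal F) := \mathrm{Ext}\left(Q, \RG(X, \mathcal F) \Lt_{B/\xi^{d+1}} \Lambda/\xi^{d+1}\right).
\]
This is an $A$-linear cohomological functor. Since $\xi$ is a nonzero divisor in both $B$ and $\Lambda$, the periodic resolution of $\overline B$ by $\xi$ and $\xi^d$ shows that $\overline B \Lt_{B/\xi^{d+1}} \Lambda/\xi^{d+1} = O_m$. For a complex of $\overline B$-modules, we thus have
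\[
\bH(\mathcal F) = \mathrm{Ext}\left(Q, \RG(X, \mathcal F \Lt_{\overline B} O_m)\right).
\]
In particular, the map in the statement is $\bH(\Omega_X^{\geq i} \otimes \overline B) \to \bH(\Omega_X^i \otimes \overline B[-i])$, and the morphisms $s_j$ and $r_j$ of proposition \ref{ht} induce maps between $\bH(\Omega_X^j \otimes \overline B[-j])$ and $\bH(\overline K)$.

Write $K' := K/\xi^{d+1}K$. Corollary \ref{liftcl} provides $\lambda \in O$, with $v(\lambda) \leq (d+1)\varepsilon$, that kills the cokernel of $\bH(K') \to \bH(\overline K)$. Next, consider the triangles
\[
\Omega_X^{j+1} \otimes O_m[-j-1] \to \tau^{>j}\mathcal K_X \to \tau^{>j+1}\mathcal K_X \to.
\]
The first map, multiplied by $\alpha_{j+1}$, factors through $\mathcal K_X$ by means of $s_{j+1}$. By descending induction on $j$, the product $\alpha_{j+1} \cdots \alpha_d$ kills the cokernel of $\bH(\overline K) \to \bH(\overline K/\tau^{\leq j}\overline K)$. Let $\gamma \in A$ be a lifting of $\lambda\alpha_1 \cdots \alpha_d$. It kills the cokernel of $\bH(K') \to \bH(\overline K/\tau^{\leq j}\overline K)$ for all $j \geq 0$.

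We claim that $\gamma^{d-j}$ kills the cokernel of $\bH(K') \to \bH(K/K_j)$. This is trivial for $j = d$. For $j < d$, lemma \ref{nyg} gives an exact sequence
\begin{equation} \label{seq}
\bH(K/K_{j+1}) \overset\xi\longrightarrow \bH(K/K_j) \to \bH(\overline K/\tau^{\leq j}\overline K).
\end{equation}
The first map is compatible with multiplication by $\xi$ on $\bH(K')$, and the claim follows by descending induction.

Now, let $x \in \bH(\Omega_X^i \otimes \overline B[-i])$. We choose $z \in \bH(K')$ with image $\lambda s_i(x)$ in $\bH(\overline K)$. Since $s_i$ factors through $\tau^{\leq i}\mathcal K_X$, the image of $z$ in $\bH(K/K_i)$ comes from $\bH(K/K_{i+1})$ in \eqref{seq}. By the claim, there exists $z' \in \bH(K')$ such that $\gamma^{d-1}z - \xi z'$ vanishes in $\bH(K/K_i)$. This element therefore comes from some
\[
z'' \in \bH(K_i/\xi^{d+1}K).
\]
Let $x'$ be the image of $z''$ in $\bH(\Omega_X^i \otimes \overline B[-i])$. By lemma \ref{nyg}, it lifts to $\bH(\Omega_X^{\geq i} \otimes \overline B)$.

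The image of $z''$ in $\bH(\overline K)$ is $\theta(\gamma)^{d-1}\lambda s_i(x)$, and we apply $r_i$ to it. The restriction of $r_i$ to $\tau^{\leq i}\mathcal K_X$ is determined by its effect on $\mathcal H^i$, so it is $\alpha_{d-i}$ times the canonical projection. We obtain
\[
\alpha_{d-i}\,x' = \theta(\gamma)^{d-1}\lambda\,\alpha_i\alpha_{d-i}\,x.
\]
Hence $\theta(\gamma)^{d-1}\lambda\alpha_i\alpha_{d-i}$ kills the cokernel. Finally, both $v(\theta(\gamma))$ and $v(\lambda\alpha_i\alpha_{d-i}) \leq (2d+1)\varepsilon$ are at most $\frac 12(d+1)(d+2)\varepsilon$.
\end{proof}

In the next statement, $n$ is again arbitrary and $c$ is as in \eqref{const}.

\begin{thm} \label{split}
Let $X$ be a smooth proper $R_n$-scheme of relative dimension $d$ and $0 \leq i \leq d$. If $m \leq n-c$, then there exists a morphism
\[
\RG(X_m, \Omega^i)[-i] \to \RG(X_m, \Omega^{\geq i})
\]
in the derived category of $R_m$-modules whose composite with the projection is multiplication by $p^c$. The same holds for $m = n$ with $p^{2c}$ instead of $p^c$.
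\end{thm}

\begin{proof}
The case $i = d$ is trivial. For the first assertion, we may assume that $n = m+c$ and take $s = c$. Then $D \geq \frac 12(d+1)^3 \geq 3d+1$. Let $Q := \RG(X_m, \Omega^i)[-i]$, and let
\[
\kappa : Q \to \RG(X_m, \Omega^{\geq i+1})[1]
\]
be the boundary map. We have to show that $p^c\kappa = 0$.

The complex $Q$ is perfect over $R_m$, hence also over $W_m$. By adjunction, $W_m$-linear morphisms out of $Q$ are $R_m$-linear morphisms out of $R_m \otimes_{W_m} Q$, and the identity corresponds to the multiplication $u : R_m \otimes_{W_m} Q \to Q$. Proposition \ref{surj} then shows that, after extension of scalars to $O$, the morphism $\kappa \circ u$ is killed by an element of valuation at most $\frac 12d(d+1)(d+2)\varepsilon$.

The class of the polynomial $(E(x) - E(x'))/(x - x')$ in $R \otimes_W R$ is killed by $x - x'$ and is sent to $\mathfrak d$ by multiplication. It defines an $R_m$-linear map $Q \to R_m \otimes_{W_m} Q$ whose composite with $u$ is $\mathfrak d$. Thus $\kappa \otimes 1$ is killed by an element of valuation at most
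\[
\tfrac 12d(d+1)(d+2)\varepsilon + v(\mathfrak d) \leq \tfrac 12(d+1)^3\varepsilon \leq c,
\]
and $p^c\kappa = 0$ by faithful flatness.

The second assertion is trivial when $n \leq c$. Otherwise, we set $m := n - c$ and take the composite
\[
\RG(X, \Omega^i)[-i] \to \RG(X_m, \Omega^i)[-i] \to \RG(X_m, \Omega^{\geq i}) \overset{p^c}\longrightarrow \RG(X, \Omega^{\geq i}). \qedhere
\]
\end{proof}

\begin{cor}
All the differentials of the Hodge--de Rham spectral sequence of $X/R_n$ are killed by $p^{2c}$. Moreover, for each $r$, there exists an $R_n$-linear map
\[
\bigoplus_{i+j=r} \rH^j(X, \Omega^i_X) \to \rH^r_{\mathrm{dR}}(X/R_n)
\]
whose kernel and cokernel are killed by $p^{2c(d+1)}$.
\end{cor}

\begin{proof}
By the theorem, $p^{2c}E_1$ consists of permanent cycles. The sum over $i$ of the morphisms of the theorem is a map to $\RG_{\mathrm{dR}}(X/R_n)$. Its cone is a successive extension of $d+1$ cones of multiplication by $p^{2c}$, and the cohomology of each of them is killed by $p^{2c}$.
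\end{proof}

\begin{rmks}
\begin{enumerate}
\item When $R = W$ and $p - 1 > \frac 12(d+1)^3$, we have $c = 1$ and the proof gives $\kappa = 0$. The Hodge filtration of $X_{n-1}$ is then split.
\item The factor $p^c$ cannot be removed in general, even when $X$ lifts to $W$, because of the example in \cite{Pet23}.
\end{enumerate}
\end{rmks}

%%%%%%%%%%%%%%%%%%
\section{Liftings} \label{sec6}

We show that, for Fano and Calabi--Yau varieties, the existence of a lifting to $R$ can be tested at an explicit finite level.

If $X$ is a smooth $R_n$-scheme with tangent sheaf $\mathcal T$ and $m \leq n$, we denote by
\[
o_m(X) \in \rH^2(X_m, \mathcal T)
\]
the obstruction to lifting $X$ to $R_{n+m}$. Here we identify the ideal $p^nR_{n+m}$ with $R_m$. Thanks to lemma \ref{hensel} in the appendix, it is sufficient to bound the order of these classes.

\subsection*{Fano case}

\begin{thm} \label{fano}
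Let $X$ be a smooth proper $R_n$-scheme of relative dimension $d$ whose anticanonical bundle is ample. If $n \geq 2b+1$, then $X_{n-b}$ lifts to a smooth projective $R$-scheme.
\end{thm}

\begin{proof}
Let $X'$ be a smooth lifting of $X_1$ to $R_r$ with $r \geq n$, and set $m := b+1 \leq r - b$. The ring $R_m$ is self-injective. By Serre duality, $\rH^2(X'_m, \mathcal T)$ is then the $R_m$-dual of $\rH^{d-2}(X'_m, \Omega^1 \otimes \Omega^d)$. This group is killed by $p^b$, by theorem \ref{vanish} applied to the anticanonical bundle of $X'$. Lemma \ref{hensel}, with $a = b$, provides a formal lifting of $X_{n-b}$. Its anticanonical bundle is ample, so it is algebraizable by Grothendieck's existence theorem.
\end{proof}

\begin{cor}
A smooth Fano variety of dimension $d$ over $k$ lifts to $W$ if and only if it lifts to $W_N$ for
\[
N = 2\left\lceil \frac{2(d+1)}{p-1} \right\rceil + 1.
\]
\end{cor}

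\begin{rmk}
When $d \leq p$, a lifting to $W_2$ is enough, because it forces $\rH^2(X_k, \mathcal T) = 0$ by \cite{DI}. For $d > p$, we claim neither that this group vanishes nor that the given lifting to $W_N$ extends.
\end{rmk}

\subsection*{Calabi--Yau case}

\begin{thm} \label{cy}
Let $X$ be a smooth projective $R_n$-scheme of relative dimension $d$ such that $X_k$ has trivial canonical bundle and $\rH^1(X_k, \mathcal O) = 0$. Assume that $p^t$ kills the torsion of $\rH^{d+1}_{\mathrm{cris}}(X_1/R)$ and set $a := t + dc$. If $n \geq 2a+1$, then $X_{n-a}$ lifts to a smooth formal scheme over $R$.
\end{thm}

\begin{proof}
Let $X'$ be a smooth lifting of $X_1$ to $R_r$ with $r \geq n$, and set $m := a+1 \leq r - c$. The scheme $X'$ is projective, because a suitable $p$-power of an ample line bundle on $X_1$ lifts to it. Since $\rH^1(X_k, \mathcal O) = 0$, the sheaf $\Omega^d_{X'}$ has a generator $\omega$.

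Let $\beta \in \rH^{d+1}(X'_m, \Omega^{\geq d-1})$ be the class attached to $\omega$ by proposition \ref{kodaira} in the appendix. Then $p^t\beta$ vanishes in de Rham cohomology. By theorem \ref{split}, the kernel of each of the maps
\[
\rH^{d+1}(X'_m, \Omega^{\geq i+1}) \to \rH^{d+1}(X'_m, \Omega^{\geq i})
\]
is killed by $p^c$. Hence $p^a\beta = 0$. Contraction with $\omega$ is an isomorphism $\mathcal T \simeq \Omega^{d-1}$, and we obtain $p^ao_m(X') = 0$. We can therefore apply lemma \ref{hensel}.
\end{proof}

\begin{rmk}
Lukas Brantner and Lenny Taelman prove in \cite{BT} that a Calabi--Yau variety is unobstructed when its crystalline cohomology is torsion free and its Hodge--de Rham spectral sequence degenerates. In theorem \ref{cy}, both hypotheses are replaced with a lifting to a finite level, and the conclusion is only the existence of a formal lifting.
\end{rmk}

%%%%%%%%%%%%%%%%%%
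\appendix
\section{Appendix}

We prove the two facts about obstruction classes that were used in section \ref{sec6}. The first one is a form of Hensel's lemma. The second one is the classical principle that the obstruction to deforming a variety maps to the obstruction to deforming its Hodge filtration, which also underlies \cite{BT}. We use the obstruction theory of \cite{Ill}, chapter III.

\subsection{Successive approximation}

\begin{lem} \label{hensel}
Let $a \geq 1$, $n \geq 2a+1$, and let $X$ be a smooth proper $R_n$-scheme. Assume that $p^ao_{a+1}(X') = 0$ for every smooth lifting $X'$ of $X_1$ to $R_r$ with $r \geq n$. Then $X_{n-a}$ lifts to a smooth formal scheme over $R$.
\end{lem}

\begin{proof}
Let $X'$ be such a lifting. The surjections $R_{r+a+1} \to R_r$ and $R_{r+1} \to R_{r-a}$ have kernels of square zero, because $r \geq 2a+1$. Both kernels are free of rank one over $R_{a+1}$. The first extension maps to the second one, and the induced map on kernels is multiplication by $p^a$. By functoriality, the obstruction to lifting $X'_{r-a}$ to $R_{r+1}$ is $p^ao_{a+1}(X') = 0$.

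Starting from $X^{(n)} := X$, we thus obtain smooth $R_r$-schemes $X^{(r)}$ and isomorphisms $X^{(r+1)}_{r-a} \simeq X^{(r)}_{r-a}$. The schemes $X^{(r)}_{r-a}$ form the required formal lifting.
\end{proof}

\subsection{Obstructions and crystalline cohomology}

\begin{prop} \label{kodaira}
Let $X$ be a smooth projective $R_n$-scheme of relative dimension $d$, $\omega \in \rH^0(X, \Omega^d)$ and $m < n$. Assume that $p^t$ kills the torsion of $\rH^{d+1}_{\mathrm{cris}}(X_1/R)$. Then there exists $\beta \in \rH^{d+1}(X_m, \Omega^{\geq d-1})$ such that
\begin{enumerate}
\item the image of $\beta$ in $\rH^{d+1}_{\mathrm{dR}}(X_m/R_m)$ is killed by $p^t$,
\item the image of $\beta$ in $\rH^2(X_m, \Omega^{d-1})$ is, up to sign, the contraction of $o_m(X)$ with $\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
The ideal $I := p^nR_{n+m}$ inherits divided powers from $(p)$. We have $I^{[2]} = 0$, because $v(p^{ni}/i!) \geq 2n-1 \geq n+m$ for $i \geq 2$. We embed $X$ in a projective space $\mathbb P$ over $R_{n+m}$, with ideal $J$. Let $(\mathcal D, \mathcal J)$ be the PD-envelope of $J$, compatible with the divided powers of $p$.

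Locally, $J$ is generated by $p^n$ and part of a system of coordinates. The latter cuts out a smooth lifting of $X$, over which $\mathcal D$ is a divided polynomial algebra (\cite{BO}, proposition 3.32). If $\mathcal N$ denotes the augmentation ideal of this algebra, then $\mathcal J^{[i]} = \mathcal N^{[i]} + I\mathcal N^{[i-1]}$.

Set $F^i := \mathcal J^{[i-\bullet]} \otimes \Omega^\bullet_{\mathbb P}$, and let $\overline F{}^i$ be its image modulo $I$. The local description gives exact sequences
\begin{equation} \label{fil}
0 \to I \otimes \overline F{}^{i-1} \to F^i \to \overline F{}^i \to 0.
\end{equation}
By the filtered Poincar\'e lemma (\cite{BO}, theorems 7.1 and 7.2), the projection $\overline F{}^i \to \Omega_X^{\geq i}$ is a quasi-isomorphism of complexes of flat $R_n$-modules, and $F^0$ computes the crystalline cohomology of $X_1$ over $R_{n+m}$. We let $\beta$ be the boundary of $\omega$ in \eqref{fil} for $i = d$.

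Write $G := \RG_{\mathrm{cris}}(X_1/R)$. By base change (\cite{BO}, theorem 7.24), the sequence \eqref{fil} for $i = 0$ induces the triangle of derived reductions $G/p^m \to G/p^{n+m} \to G/p^n \to$. Its boundary map in degree $d$ factors through the torsion of $\rH^{d+1}(G)$. This proves the first assertion.

The graded pieces of \eqref{fil} are exact sequences of complexes of $\mathcal O_X$-modules, locally split in each degree. They define classes
\[
\kappa_i \in \mathrm{Ext}^2_{\mathcal O_X}(\Omega^i_X, I \otimes \Omega_X^{i-1}),
\]
and the image of $\beta$ in $\rH^2(X_m, \Omega^{d-1})$ is $\kappa_d(\omega)$. The complex $F^1/F^2 = [J/J^2 \to \Omega^1_{\mathbb P} \otimes \mathcal O_X]$ is, up to a shift, the truncated cotangent complex of $X$ over $R_{n+m}$. Therefore $\kappa_1 = \pm o_m(X)$.

The filtration $F$ is multiplicative and $I^2 = 0$, so that the classes $\kappa_i$ satisfy the Leibniz rule. We apply it to the product $\Omega^1_X \otimes \Omega^d_X \to \Omega^{d+1}_X = 0$ and get
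\[
\kappa_1 \otimes 1 = \pm\, 1 \wedge \kappa_d \quad \text{in} \quad \mathrm{Ext}^2_{\mathcal O_X}(\Omega^1_X \otimes \Omega^d_X, I \otimes \Omega^d_X).
\]
Since the pairing $\Omega^1_X \otimes \Omega_X^{d-1} \to \Omega^d_X$ is perfect, this means that $\kappa_d$ is contraction with $\pm\kappa_1$. The second assertion follows.
\end{proof}

\end{document}
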